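\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{TA}{Theorem~A}
\newtheorem*{TB}{Theorem~B}
\theoremstyle{definition}
\newtheorem*{defin*}{Definition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\nm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbf R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{On P\'olya's inequality for the Stokes eigenvalues\\ in large dimensions}
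\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the analogue of P\'olya's conjecture for the Stokes operator in all sufficiently large dimensions. On every open set of finite volume, and at every energy, the counting function lies below its Weyl term. The difference is bounded from below in terms of the heat content of the set.
\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^n$ be a non-empty open set of finite volume. We write
$$
0<\lambda_1\le\lambda_2\le\ldots\le\lambda_j\le\ldots
$$
for the eigenvalues of the Stokes problem
$$
-\Delta u+\nabla f=\lambda u,\qquad\operatorname{div}u=0,\qquad u|_{\partial\Omega}=0.
$$
They are defined by the form $\int\abs{\nabla u}^2$ on the $H^1$-closure of the smooth, compactly supported, divergence-free fields. Let $\cN(\lambda)$ be the number of eigenvalues below $\lambda$, and let $\omega_n$ be the volume of the unit ball. For regular domains, M\'etivier~\cite{Me} and Babenko~\cite{Bab} found the asymptotics
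$$
\cN(\lambda)\sim(n-1)(2\pi)^{-n}\omega_n\abs\Omega\lambda^{n/2},\qquad\lambda\to\infty.
$$

P\'olya conjectured that for the Dirichlet Laplacian the Weyl term bounds the counting function at all energies, and proved this for tiling domains~\cite{Po}. Other known cases include certain products~\cite{La} and balls~\cite{FLPS}. For bounded simply connected planar domains, a proof by means of a unitary boundary monodromy has been announced by Tang and Wang; see~\cite{Bau}. For arbitrary sets, the inequalities of Berezin~\cite{Be} and Li and Yau~\cite{LY} give the conjectured bound up to the factor $(1+2/n)^{n/2}$.

The same question arises for the Stokes operator, and P\'olya's argument again covers tiling domains. For arbitrary sets, Ilyin~\cite{Il1} proved the Berezin--Li--Yau inequality
$$
\frac1j\sum_{i=1}^j\lambda_i\ge\frac n{n+2}\,4\pi^2\left(\frac j{(n-1)\omega_n\abs\Omega}\right)^{2/n},
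$$
and later added a lower order term~\cite{Il2}. For the counting function this also loses the factor $(1+2/n)^{n/2}$, which tends to $e$. As far as we know, the sharp inequality for all sets has not been proved in any dimension. It does not follow by applying a scalar inequality to each component, since that gives the factor $n$ in place of $n-1$.

We prove the sharp inequality in large dimensions, with a remainder.

\begin{TA}
There exist absolute constants $n_0$ and $c>0$ such that for every $n\ge n_0$, every open set $\Omega\subset\R^n$ of finite volume, and every $\lambda>0$,
$$
\cN(\lambda)\le(n-1)\frac{\omega_n}{(2\pi)^n}\lambda^{n/2}\left(\abs\Omega-c\int_\Omega\bigl(1-e^{(n/\lambda)\Delta}\one_\Omega\bigr)dx\right).
$$
Here $e^{s\Delta}$ is the heat semigroup of $\R^n$.
\end{TA}

The integral is positive and continuous in $\lambda$. Letting $\lambda$ decrease to $\lambda_j$, we obtain P\'olya's inequality in its strict form.

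\begin{TB}
For $n\ge n_0$ the Stokes eigenvalues of every open set $\Omega\subset\R^n$ of finite volume satisfy
$$
\lambda_j>4\pi^2\left(\frac j{(n-1)\omega_n\abs\Omega}\right)^{2/n},\qquad j=1,2,\ldots
$$
\end{TB}

The number $n_0$ comes from a compactness argument and is not computed. Small dimensions, in particular $n=2$ and $n=3$, remain open.

In the proof we regard a random direction as time, and bound $\cN$ by the phase of a linear Hamiltonian system, as in the oscillation theory of Lidskii~\cite{Li}. Away from the boundary this phase is exactly the Weyl term, so that all errors are measured by the heat content. We then use an alternative in the spirit of Lions~\cite{Lio}. If a part of the complement of $\Omega$ is infinitely dilute, it removes far more eigenvalues than its volume accounts for. The corrector that shows this is related to the bounds of Hashin and Shtrikman~\cite{HSh}. Otherwise the boundary operators are compact in a suitable sense, and the system can be frozen on long time intervals. The frozen system is estimated by Berezin's inequality and by a commutator identity of the type used by Harrell and Stubbe~\cite{HS}. This step is an approximate version of Laptev's argument for products~\cite{La}. Finally, the divergence constraint removes exactly one of the $n$ Weyl terms, with an error that is small compared with the gain from the other $n-1$.

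\section{Preliminaries}
\subsection{Notation. The heat content}
By scaling and exhaustion we may assume that $\lambda=n$ and that $\Omega$ is bounded. Then $\cN=\cN(n)$ is the largest dimension of a space of divergence-free fields in $C_0^\infty(\Omega;\R^n)$ on which
$$
Q(u)=\int\abs{\nabla u}^2-n\abs u^2
$$
is negative definite. We put
$$
d=n-1,\quad w=(2\pi)^{-n}\omega_nn^{n/2},\quad K=\R^n\setminus\Omega,\quad\theta=e^\Delta\one_\Omega,\quad B=\int_\Omega(1-\theta)=\int_K\theta.
$$
The claim becomes $\cN\le dw(\abs\Omega-cB)$. The dimension is always large. Constants in $\lesssim$ and $O(\cdot)$ do not depend on $n$ or $\Omega$, but may depend on parameters fixed beforehand. The Fourier transform is unitary.

\begin{lemma}\label{heat}
For integers $s\ge1$ and for $r>1$ we have
$$
\nm{\one_\Omega-e^{s^2\Delta}\one_\Omega}_{L^1}\le2sB,\qquad\int\abs{\hat\one_\Omega}^2\min(\abs\xi^r,1)\,d\xi\lesssim B,\qquad\abs{\nabla\theta}^2\le\theta^2\log(1/\theta).
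$$
\end{lemma}
\begin{proof}
Let $z$ be a centred Gaussian vector with covariance $2$. By the triangle inequality,
$$
2\int\abs{\hat\one_\Omega}^2(1-e^{-s^2\abs\xi^2})=\mathbf E\nm{\one_\Omega(\cdot+sz)-\one_\Omega}_{L^1}\le s\,\mathbf E\nm{\one_\Omega(\cdot+z)-\one_\Omega}_{L^1}=2sB.
$$
This gives the first claim. It also gives $\int_{\abs\xi>1/s}\abs{\hat\one_\Omega}^2\lesssim sB$, and the second claim follows by dyadic summation. The third is Hamilton's estimate~\cite{Ha}. Indeed, $\nabla\theta/\theta$ is the mean of $z/2$ conditioned on an event of probability $\theta$. Jensen's inequality gives $\exp(\xi\cdot\nabla\theta/\theta)\le e^{\abs\xi^2/4}/\theta$ for all $\xi$, and we optimise in $\xi$.
\end{proof}

\subsection{Operator fields}
We replace $\Omega$ by its image under a uniformly distributed rotation, and denote expectation by $\mathbf E$. We write $x=(t,y)\in\R\times\R^d$; a prime on a function of $x$ denotes $\partial_t$. On the real space $L^2=L^2(\R^d)$ we consider the operators
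$$
A=-\Delta_y-n,\qquad p=A_-^{1/2},\qquad q=A_+^{1/2},\qquad P=\one(A<0),\qquad P^\perp=1-P.
$$
Negative powers of $p$ are set to zero on the range of $P^\perp$. Then
$$
Q(\psi)=\int\bigl(\nm{P\psi'}^2-\nm{p\psi}^2\bigr)dt+\cE(\psi),\qquad\cE(\psi)=\int\bigl(\nm{P^\perp\psi'}^2+\nm{q\psi}^2\bigr)dt.
$$

A \emph{field} is an operator depending measurably on $t$ and on the rotation. For example, a function on $\R^n$ that rotates with $\Omega$ is a field of multiplication operators. For a number-valued function $r$ and a field $X$ we put
$$
\tau[r]=\frac1{\pi wB}\,\mathbf E\int r\,dt,\qquad\tau(X)=\tau[\Tr X],\qquad\nm X_j=\tau(\abs X^j)^{1/j}.
$$
We use $\nm X$ for the supremum of the operator norms, and $\nm X_{\rm tr}$, $\nm X_{\rm HS}$ for the norms of a single operator. The normalisation is such that $\tau(vp)=B^{-1}\int v$ for $v\in L^1(\R^n)$. The \emph{cost} of a random subspace is its expected codimension divided by $wB$.

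Set $\ip\nu=1$ for $\nu\ge0$, and $\ip\nu=(1-\nu)/(1+\nu/n)$ for $-n<\nu<0$. Below $l$ stands for any fixed number. A \emph{weight of order} $\beta\in[0,\frac12)$ is a function with $\abs{h(\nu)}\lesssim(1+\abs\nu^{-\beta})\ip\nu^l$. A \emph{symbol of order} $\beta'\in(0,\frac12]$ is a locally absolutely continuous function, constant for $\nu\ge l$, with $\abs{f'(\nu)}\lesssim\abs\nu^{\beta'-1}\ip\nu^l$. We write $f$, $h$ for $f(A)$, $h(A)$. Thus $p$ and $p^{1/2}$ are symbols of orders $\frac12$ and $\frac14$, and $p^{-1/2}$ is a weight of order $\frac14$.

\begin{lemma}\label{two}
Let $v\in L^2(\R^n)$, and let $h$ be a weight of order $\beta$.
\begin{itemize}
\item[(i)] If $f$ is a symbol of order $\beta'>\beta$, then
$$
\nm{[v,f]h}_2^2\lesssim B^{-1}\int\abs{\hat v}^2\min(\abs\xi^{1+\beta'-\beta},1).
$$
\item[(ii)] If $h$ vanishes for $\nu\ge l$ and $\abs f\lesssim(1+\nu_+)^{-1/2}(1+\nu_-)^l$, then
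$$
\nm{fvh}_2^2\lesssim\frac1B\int\frac{\abs{\hat v}^2}{1+\abs\xi^2},\qquad\nm{f(\partial_tv)h}_2^2\lesssim\frac1{nB}\int\abs{\hat v}^2\min(\abs\xi^2,1).
$$
\item[(iii)] For such $h$ we have $\nm{\one(A>\Lambda)vh}_2^2\lesssim(\Lambda B)^{-1}\int\abs{\nabla v}^2$, uniformly in large $\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
Write the rotated frequency as $\xi=(\xi_1,\zeta)$. For $\eta\in\R^d$ put
$$
\nu=\abs\eta^2-n,\qquad\gamma=\eta\cdot\zeta/\abs\zeta,\qquad\omega=\abs\zeta^2+2\abs\zeta\gamma,
$$
so that $\abs{\eta+\zeta}^2-n=\nu+\omega$. By Plancherel's theorem,
\begin{equation}\label{kernel}
\nm{fvh}_2^2=B^{-1}\,\mathbf E\int\abs{\hat v}^2\,\mathcal K(\zeta)\,d\xi,\qquad\mathcal K(\zeta)=\iint f(\nu+\omega)^2h(\nu)^2\,d\mu(\nu,\gamma),
\end{equation}
where
$$
d\mu=\frac{n-2}{2\pi n}\Bigl(1+\frac{\nu-\gamma^2}n\Bigr)_+^{(n-4)/2}d\nu\,d\gamma.
$$
On $\{\nu\le l\}$ we have $\ip\nu^l\,d\mu\lesssim e^{(\nu-\gamma^2)/4}\,d\nu\,d\gamma$.

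In (i) the factor $f(\nu+\omega)$ is replaced by $f(\nu+\omega)-f(\nu)$. The symmetry $\eta\mapsto-\eta-\zeta$ allows us to assume $\omega\ge0$, and hence $\nu\le l$, if we replace $h(\nu)^2$ by $h(\nu)^2+h(\nu+\omega)^2$. For $\omega\le1$ we integrate separately over $\abs\nu\le2\omega$ and $\abs\nu>2\omega$, and find that the $\nu$-integral is $O(\omega^{1+\beta'-\beta})$. For $\omega\ge1$ it is bounded. Integration in $\gamma$ gives (i).

In (ii) we use $\omega\ge-\gamma^2$ and $1+\abs\zeta^2\lesssim(1+(\nu+\omega)_+)(1+\abs\nu+\gamma^2)$. They give $\mathcal K\lesssim(1+\abs\zeta^2)^{-1}$. It remains to note that $\mathbf E\,\xi_1^2=\abs\xi^2/n$ and $\mathbf E(\xi_1^2/\abs\zeta^2)=1/(n-3)$. In (iii) we must have $\omega>\Lambda-l$, and Chebyshev's inequality gives $\mathcal K\lesssim\abs\zeta^2/\Lambda$.
\end{proof}

We use two consequences repeatedly. First, let $\chi$ be an indicator with $\nm{\chi-\one_\Omega}_{L^1}\lesssim B$. Then $\nm{[\chi,f]h}_2\lesssim1$ in (i). Since the inequality $\beta'>\beta$ is strict and $l$ is arbitrary, this field changes arbitrarily little in $\nm\cdot_2$ when we cut $h$ off near $0$ and at very negative $\nu$, and make $f$ constant at very negative $\nu$. We call this \emph{truncation}.

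Second, call a sequence of indicators $g$ \emph{dilute} if $\int g\lesssim B$ and $\int ge^\Delta g=o(B)$ as $n\to\infty$. Then
\begin{equation}\label{dilute}
\int\abs{\hat g}^2(1+\abs\xi^2)^{-1}=o(B),
\end{equation}
so that $\nm{fgh}_2=o(1)$ in (ii).

The next lemma is a form of the Birman--Schwinger principle.

\begin{lemma}\label{codim}
Let $X$ be a field, and let $r\ge0$ be a self-adjoint operator with trivial kernel, independent of $t$. Then $\int\nm{X\psi}^2dt\le\int(\nm{\psi'}^2+\nm{r\psi}^2)dt$ on a subspace of cost at most $\frac\pi2\nm{Xr^{-1/2}}_2^2$.
\end{lemma}
\begin{proof}
The squared Hilbert--Schmidt norm of $X(-\partial_t^2+r^2)^{-1/2}$ equals $\frac12\int\nm{Xr^{-1/2}}_{\rm HS}^2dt$. It bounds the number of singular values greater than one.
\end{proof}

\subsection{Trace inequalities}
For an indicator $\chi$ put $\bar\chi=1-\chi$. For a function $F$ and a symbol $v$ we define
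$$
\cD(F,v)=\tau\bigl(\chi F(\chi v\chi)\chi-\chi F(v)\chi\bigr).
$$
Berezin's inequality~\cite{Be} states that $\cD(F,v)\le0$ for convex $F$. Applied to $\frac12\nm{F''}_\infty x^2\pm F(x)$, it gives the estimate of Laptev and Safarov~\cite{LS},
\begin{equation}\label{LS}
\abs{\cD(F,v)}\le\tfrac12\nm{F''}_\infty\nm{\bar\chi v\chi}_2^2.
\end{equation}
Rotfel'd's inequality~\cite{Ro} states that $\Tr F(X+Y)\le\Tr F(X)+\Tr F(Y)$ for compact $X,Y\ge0$ and concave $F\ge0$ with $F(0)=0$. We also use the fact that $\Tr F(X)$ is monotone or concave in $X$ whenever $F$ is.

\subsection{An oscillation lemma}
Let $\cH$ be a real Hilbert space, and let $J(a,\varpi)=(-\varpi,a)$ on $\cH\oplus\cH$. For a trace-class quadratic form $h(a,\varpi)$ define its \emph{rate} by
$$
\varrho(h)=\sup\{\Tr h|_L:\ JL=L^\perp\}.
$$
The rate is monotone and subadditive, and $\abs{\varrho(h)}\le\nm h_{\rm tr}$. It equals $\frac12\Tr h$ when $h$ is $J$-invariant. For $h=\ip{\varpi,k\varpi}+\ip{a,Ua}$ it equals
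\begin{equation}\label{rate}
\varrho(k,U)=\sup_{0\le S\le1}\Tr\bigl(k(1-S)+US\bigr)=\Tr k+\Tr(U-k)_+.
\end{equation}
Let $G$ be positive and invertible, with $G-1$ of trace class. We denote by $\varrho_G(h)$ the rate of $h(G^{-1/2}a,G^{1/2}\varpi)$. By~\eqref{rate},
$$
\varrho_G(k,k+D)-\Tr k=\Tr(G-1)k+\Tr\bigl(G^{-1/2}(k+D)G^{-1/2}-G^{1/2}kG^{1/2}\bigr)_+.
$$
Hence, if $\nm{G^{\pm1}}\lesssim1$, adding $(k_1,D_1)$ to $(k,D)$ changes this quantity by
\begin{equation}\label{sens}
O\bigl(\nm{(G-1)k_1}_{\rm tr}+\nm{D_1}_{\rm tr}\bigr).
\end{equation}

\begin{lemma}\label{osc}
Let $h_t$ be forms with locally integrable trace norms and $h_t(0,\varpi)\ge0$. Let $G(t)=G_j$ on the intervals of a locally finite partition of $\R$. Suppose that $Q$ is negative definite on a finite-dimensional space $\mathcal X$, and that $u\mapsto a$ is a linear map from $\mathcal X$ to compactly supported paths in $H^1(\R;\cH)$ such that
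$$
\int\bigl(2\ip{\varpi,a'}-h_t(a,\varpi)\bigr)dt\le Q(u)
$$
for all bounded measurable $\varpi$. Then
$$
\pi\dim\mathcal X\le\int\varrho_{G(t)}(h_t)\,dt+\sum_j\nm{\log G_j}_{\rm tr}.
$$
\end{lemma}
\begin{proof}
The rates are non-negative, so we may work on a compact interval. We first reduce to finite dimension. Restrict $\varpi$ to a large finite-dimensional subspace, and let $a_1$ be the projection of $a$ to it. We have
$$
h(a,\varpi)\le(h+\eps\abs h)(a_1,\varpi)+(1+\eps^{-1})\abs h(a-a_1,0).
$$
The integral of the last term tends to zero as the subspace increases, uniformly on the unit sphere of $\mathcal X$. The asserted bound is continuous under trace-norm approximation of $h$ and $G_j$. Thus we may assume that $\dim\cH<\infty$ and that $h_t(0,\cdot)$ is uniformly positive.

Let $(a,\varpi)$ be the matrix solution of the Hamiltonian system of $h/2$ with initial value $(0,1)$. By the Morse index theorem~\cite{Re}, $\dim\mathcal X\le\sum_t\dim\ker a(t)$, where the sum is over interior times. The matrix $Z=G^{-1/2}\varpi+iG^{1/2}a$ is invertible, and $Z\bar Z^{-1}$ is unitary. It has the eigenvalue $1$ with multiplicity $\dim\ker a$. Its eigenphases start at zero, and since $h_t(0,\cdot)>0$ they cross $2\pi\mathbf Z$ only upwards. So the sum is at most $1/\pi$ times the increment of $\arg\det Z$.

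Where $G$ is constant, the derivative of $\arg\det Z$ is the trace of the transformed form on the Lagrangian subspace spanned by the solution. It is therefore at most $\varrho_G(h_t)$. At a jump we deform $G_j$ to $1$, and then $1$ to $G_{j+1}$, through their powers. This does not change $\ker a$, so it creates no crossings. It changes $\arg\det Z$ by at most $\frac12(\nm{\log G_j}_{\rm tr}+\nm{\log G_{j+1}}_{\rm tr})$.
\end{proof}

\section{Proof of Theorem~A: the alternative}\label{alt}
\subsection{The setup}
Let $c_0\le1$ be the absolute constant from Lemma~\ref{smooth} below. If Theorem~A fails with $c=c_0/2$, there are dimensions $n\to\infty$ and bounded sets $\Omega=\Omega_n$ such that
\begin{equation}\label{contr}
\cN>dw\bigl(\abs\Omega-c_0B/2\bigr).
\end{equation}
From now on all objects depend on $n$. A quantity \emph{can be made small} if its upper limit as $n\to\infty$ can be made arbitrarily small by a choice of parameters independent of $n$.

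The ratios $\abs{K\cap\{\theta>1-\eps\}}/B$ and $\abs{\Omega\cap\{\theta\le\eps\}}/B$ are at most $2$ for $\eps\le\frac12$. After passing to a subsequence, they converge for all rational $\eps$. Denote the limits of these limits as $\eps\to0$ by $\fm_+$ and $\fm_-$. Choose $\eps_n\to0$ so slowly that
$$
\abs{K\cap\{\theta>1-\eps_n\}}/B\to\fm_+,\qquad\abs{\Omega\cap\{\theta\le\eps_n^3\}}/B\to\fm_-.
$$

If $\fm_+>0$, we put $\Omega_1=\Omega$ and $\vartheta=0$. If $\fm_+=0$, we put
$$
\Omega_1=\Omega\cap\{\theta>\eps_n^3\},\qquad\Omega_0=\Omega\cap\{\theta<\eps_n\}.
$$
In this case $\one_{\Omega_0}$ is dilute. By Lemma~\ref{heat} the function $(\log1/\theta)^{1/2}$ is $\frac12$-Lipschitz. So there is a smooth function $\vartheta$ with values in $[0,\pi/2]$, equal to $0$ where $\theta\ge\eps_n^{3/2}$ and to $\pi/2$ where $\theta\le\eps_n^{5/2}$, such that $\sup\abs{\nabla\vartheta}\to0$.

In both cases we set
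$$
\chi=\one_{\Omega_1},\qquad k_0=p^{1/2}\chi p^{1/2},\qquad C=\bar\chi p\chi=\bar\chi[p,\chi].
$$
Then $\tau(k_0)=\abs{\Omega_1}/B$. Also $\nm C^2\le n/4$, because $0\le p\le\sqrt n$. For $\psi=\chi\psi$ we have
\begin{equation}\label{split}
\nm{p\psi}^2=\nm{\chi p\psi}^2+\nm{C\psi}^2.
\end{equation}
Let $\cH=PL^2\oplus L^2$. We extend $p$ and $k_0$ by zero to the second summand.

\begin{defin*}
A \emph{comparison system} consists of a linear map
$$
\psi\mapsto a=\bigl(p^{1/2}(\psi+Z\psi),\,Y\psi\bigr)\in\cH,
$$
of fields $T:PL^2\to\cH$, $k\ge TT^*$ and $U$, and of a piecewise constant field $G$. Either $Z=0$, and then we put $\kappa_0=1$; or $\vartheta=0$ and $Z$ has the form~\eqref{Z} below, and then we put $\kappa_0=\frac34$. We require the following.
\begin{itemize}
\item[(a)] For $\psi$ in a subspace of $C_0^\infty(\Omega_1)$ of cost $\mathfrak c$, the path $a$ lies in $H^1$, and for all $\varpi$
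\begin{multline*}
\int\bigl(2\ip{\varpi,a'}-2\ip{T^*\varpi,\psi'}+\nm{p\psi}^2+\nm{\abs{\nabla\vartheta}\psi}^2\bigr)dt\\
\le\int\bigl(\ip{\varpi,(k-TT^*)\varpi}+\ip{a,Ua}\bigr)dt+\kappa_0\cE(\psi).
\end{multline*}
\item[(b)] The field $U-k_0$ is a sum of a fixed number of terms $\pm X_i^*X_i$ with $\nm{X_i(1+p)^{1/2}}_2\lesssim1$ and $\nm{X_ip^{1/2}}\lesssim\sqrt n$. Moreover, $p^{1/2}(U-p)p^{1/2}\le4n/5$.
\item[(c)] The norms $\nm{k-k_0}_1$, $\nm{T-p^{1/2}\chi P}_1$, $\nm{G^{\pm1}}$, $\nm{G-1}_1$ and $\nm{(G-1)k}_1$ are bounded.
\end{itemize}
The \emph{value} of the system is
$$
\cV=\tau[\varrho_G(k,U)]+\mathfrak c+(\pi wB)^{-1}\,\mathbf E\sum_j\nm{\log G_j}_{\rm tr}.
$$
\end{defin*}

A system may depend on a further random parameter, which is then included in $\mathbf E$. The following statement is proved in Sect.~\ref{div}.

\begin{prop}\label{red}
Every comparison system satisfies $\cN\le dwB(\cV+o(1))$.
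\end{prop}

In each of the two cases we now construct a system whose value contradicts~\eqref{contr}.

\subsection{The case $\fm_+>0$: a dilute complement}
The indicator $g$ of $K\cap\{\theta>1-\eps_n\}$ is dilute. Fix $\alpha\ge200$. In this subsection $O(1)$ denotes a quantity whose upper limit is bounded independently of $\alpha$; fields are measured in $\nm\cdot_1$. Put $H=\one(A>\alpha^4)$, $E=1-H$ and $E_0=\one(-\alpha<A<0)$. We take $Y=0$, $G=1$, and
\begin{equation}\label{Z}
Z=\alpha E_0gH.
\end{equation}

\emph{The kinetic term.} Since $g\psi'=0$, we have $a'=T_1\psi'+\alpha X q\psi$, where
$$
T_1=p^{1/2}(1-\alpha E_0gE)\chi,\qquad X=p^{1/2}E_0(\partial_tg)Hq^{-1}.
$$
Lemma~\ref{two}(ii) justifies the differentiation and gives $\nm X_2=o(1)$. Put $T=T_1P$ and $k=T_1(1+P^\perp)T_1^*+8\alpha^2XX^*$. Then
\begin{equation}\label{kinA}
2\ip{\varpi,a'}-2\ip{T^*\varpi,\psi'}\le\ip{\varpi,(k-TT^*)\varpi}+\tfrac12\nm{P^\perp\psi'}^2+\tfrac18\nm{q\psi}^2.
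\end{equation}
To compute $k$, note that $\nm{p^{1/2}gE}_2=o(1)$ and $\nm{p^{1/2}\chi P^\perp}_2\lesssim1$. Further,
$$
p^{1/2}gE\chi p^{1/2}=p^{1/2}gE(\chi-\theta)p^{1/2}+p^{1/2}g\theta p^{1/2}-p^{1/2}gH\theta p^{1/2}.
$$
The first term is $o(1)$, and the second is $p^{1/2}gp^{1/2}+o(1)$. The third is $O(\alpha^{-2})$ by Lemma~\ref{two}(iii). Finally, $\nm{(1-E_0)p^{1/2}g}_2$ is exponentially small in $\alpha$. Therefore
\begin{equation}\label{kA}
k=k_0-2\alpha p^{1/2}gp^{1/2}+O(1).
\end{equation}

\emph{The potential term.} Put $z=p^{-1/2}a=P\psi+Z\psi$. Using~\eqref{split} and the bound $\nm{H\psi}\le\alpha^{-2}\nm{q\psi}$, we get
\begin{multline}\label{potA}
\nm{p\psi}^2\le\ip{a,k_0a}+8\alpha^{-2}\nm{gE_0p\chi p^{1/2}a}^2+3\nm{Cz}^2\\
+3\nm{CZ\psi}^2+3\nm{CP^\perp\psi}^2+(\tfrac18+\alpha^{-1})\nm{q\psi}^2.
\end{multline}
Write $P^\perp=E_1+E_2+H$ with $E_1=\one(0\le A<\alpha^{-2})$. Since $g\psi=0$, we have $gz=gZ\psi-gP^\perp\psi$. Hence
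$$
\nm{gz}^2\le\nm{gz}\bigl(\nm{gE_1\psi}+2\alpha\nm{H\psi}\bigr)+\nm{Egz}\nm{E_2\psi},
$$
and so
\begin{equation}\label{gainA}
\alpha\nm{gz}^2\le2\alpha\nm{gE_1\psi}^2+8\alpha^4\nm{Egz}^2+(\tfrac18+8\alpha^{-1})\nm{q\psi}^2.
\end{equation}
By Lemma~\ref{codim} with $r=q$, the integrals of $3\nm{CZ\psi}^2$, $3\nm{CP^\perp\psi}^2$ and $2\alpha\nm{gE_1\psi}^2$ add up to at most $\frac14\cE(\psi)$ on a subspace of cost $O(1)$. Adding~\eqref{kinA}, \eqref{potA} and~\eqref{gainA}, we obtain~(a) with
$$
\ip{a,Ua}=\ip{a,k_0a}-\alpha\nm{gz}^2+8\alpha^{-2}\nm{gE_0p\chi p^{1/2}a}^2+3\nm{Cz}^2+8\alpha^4\nm{Egz}^2.
$$
The norm bounds in (b) and (c) follow from Lemma~\ref{two}. Also
$$
p^{1/2}(U-p)p^{1/2}\le\frac{8n}\alpha+\frac{3n}4+8\alpha^4\le\frac{4n}5
$$
for large $n$. Since $\nm{Egp^{-1/2}}_2=o(1)$, we have
\begin{equation}\label{UA}
U=k_0-\alpha p^{-1/2}gp^{-1/2}+O(1).
\end{equation}

\emph{The rate.} For any field $0\le S\le1$, the Cauchy--Schwarz inequality gives
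$$
\tau(gP)\le\nm{(1-S)^{1/2}p^{1/2}g}_2\nm{p^{-1/2}g}_2+\nm{p^{1/2}g}_2\nm{S^{1/2}p^{-1/2}g}_2.
$$
The numbers $\tau(gP)$ and $\nm{p^{\pm1/2}g}_2^2$ are comparable to $\fm_+$. Hence
$$
\tau\bigl((1-S)p^{1/2}gp^{1/2}\bigr)+\tau\bigl(Sp^{-1/2}gp^{-1/2}\bigr)\ge c'\fm_+
$$
with an absolute constant $c'>0$. By~\eqref{rate}, \eqref{kA} and~\eqref{UA},
$$
\cV\le\abs\Omega/B-c'\alpha\fm_++O(1).
$$
For large $\alpha$, Prop.~\ref{red} contradicts~\eqref{contr}.

\subsection{The case $\fm_+=0$: compactness and freezing}\label{caseB}
Call a field \emph{finite} if $\nm X$ and $\tau[\operatorname{rank}X]$ are bounded. Call it \emph{$j$-compact} if $\nm{X-X'}_j$ can be made small with $X'$ finite. A product of two $2$-compact fields is $1$-compact.

\begin{lemma}\label{compact}
The fields $[\chi,f]h$ from Lemma~\ref{two}(i) are $2$-compact.
\end{lemma}
\begin{proof}
After truncation and subtraction of a constant, we may assume that $h=1$ and that $f$ is bounded and vanishes for $\nu\ge l$. Let $\theta_s=e^{s^2\Delta}\one_\Omega$. By Lemmas~\ref{heat} and~\ref{two}, $\nm{[\theta_s,f]}_2$ is small for large $s$. So it suffices to show that $(\chi-\theta_s)f$ is $2$-compact for fixed $s$.

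Let $\phi$ be a Lipschitz function with values in $[0,1]$, equal to $0$ below $\frac13$ and to $1$ above $\frac23$. Put
$$
\rho=\max\bigl\{\phi(\theta(1-\theta)/\eps),\ \phi(\abs{\phi(\theta)-\theta_s}/\eps)\bigr\},\qquad\Sigma=\{\rho>0\}.
$$
By Lemma~\ref{heat}, $\nm{\phi(\theta)-\theta_s}_{L^1}\lesssim sB$, and $\abs\Sigma+\int\abs{\nabla\rho}^2\lesssim B$ for fixed $\eps$. Moreover, uniformly in small $\eps$,
$$
\int(1-\rho)^2(\chi-\theta_s)^2\lesssim\abs{\Omega_1\cap\{\theta\le\eps\}}+\abs{K\cap\{\theta>1-\eps\}}+\eps sB.
$$
By the choice of $\eps_n$ and since $\fm_+=0$, the right-hand side divided by $B$ can be made small. It remains to treat $\rho f$.

Let $E=\one(A\le\Lambda)$. The projection $\Pi=\one(\one_\Sigma E\one_\Sigma>\frac12)$ is finite, because $\tau(\one_\Sigma E)\lesssim1$. On functions supported in $\Sigma$ we have $1-\Pi\le2(1-E)$ as forms. Hence $\nm{(1-\Pi)\rho f}_2^2\lesssim1/\Lambda$ by Lemma~\ref{two}(iii).
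\end{proof}

We first describe a system at a fixed time. It depends on numbers $\Lambda\ge10$ and $\kappa,\sigma,\sigma'\in(0,\frac12)$, and on a finite field of projections $\Pi$.

Let $v$ be a smooth non-increasing function with $v(\nu)\ge-\nu$, equal to $-\nu$ for $\nu\le\Lambda$ and to $-\Lambda'$ for $\nu\ge\Lambda+2$, where $\Lambda'=\Lambda+1$. Then $v_+=p^2$ and $\min(q^2,1)\le v_-\le q^2$. Write $v_-=\Lambda'(1-e^2)$, where the function $e\ge0$ equals $1$ for $\nu\le0$ and $0$ for $\nu\ge\Lambda+2$. Put
$$
N=\chi v_-\chi,\qquad X=e\chi e,\qquad\hat N=\Lambda'\Pi(X-X^2)\Pi+\sigma'\Pi,\qquad Y=\Lambda'\hat N^{-1}\Pi(1-X)e.
$$
For $\psi=\chi\psi$ and any $z\in L^2$ we have
\begin{equation}\label{mult}
\ip{\psi,N\psi}\ge2\ip{\chi ez,N\psi}-\ip{\chi ez,N\chi ez}=2\Lambda'\ip{z,(1-X)e\psi}-\Lambda'\ip{z,(X-X^2)z}.
\end{equation}

Next, let $C_\sigma=\bar\chi\min(p,1/\sigma)\chi$. Let $\Theta$ be a continuous function of $C_\sigma C_\sigma^*$ with values in $[0,1]$, equal to $0$ on $[0,\sigma]$ and to $1$ on $[2\sigma,\infty)$. It is a finite field. Put $C_1=(1-\Theta)^{1/2}C$ and
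$$
D_1=p^{1/2}\Theta p^{1/2}+2p^{-1/2}C_1^*C_1p^{-1/2},\qquad D_2=p^{1/2}\chi P^\perp\chi p^{1/2}.
$$
Since $C$ is $2$-compact and close to $C_\sigma$, the norm $\nm{C_1}_2$ is small for small $\sigma$. By truncation, the same holds for
$$
\mathfrak e=\nm{C_1}_2^2+\nm{C_1P^\perp q^{-1/2}}_2^2.
$$
Finally, we define
\begin{equation}\label{frozen}
\begin{gathered}
T_1=(p^{1/2},Y)\chi,\qquad T=T_1P,\qquad M=\chi(1+\kappa P^\perp)\chi,\\
k=T_1MT_1^*,\qquad U=(k_0+D_1)\oplus\bigl(-(1-\kappa)\hat N\bigr).
\end{gathered}
\end{equation}

The field $D=U-k$ is $1$-compact, and $\nm{(1+p)^{1/2}D}_1\lesssim1$. For the terms $D_1$ and $\kappa D_2$ this follows from Lemma~\ref{compact}, as $\Theta$ has the form $C_\sigma\Theta'C_\sigma^*$ with $\Theta'$ bounded. For the blocks containing $Y$ we use the identity $\Lambda'\chi e(1-X)=\chi v_-\chi e$. It shows that $\chi Y^*$ is $\chi P^\perp$ times a finite field. Since $k\lesssim1+p$, we also have $\nm{k^{1/2}D}_1\lesssim1$.

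Put
$$
\cR(k,U)=\Tr\bigl(k^{1/2}Uk^{1/2}\bigr)_+^{1/2},\qquad B_1=\int_{\Omega_1}(1-e^\Delta\chi).
$$
The next two lemmas are proved in Sect.~\ref{rates}.

\begin{lemma}\label{gauge}
Let $k\ge0$ be a trace-class field. Let $D$ be a symmetric $1$-compact field with $\nm{k^{1/2}D}_1\lesssim1$. Then there are fields $G$ with bounded norms $\nm{G^{\pm1}}$, $\nm{G-1}_1$ and $\nm{(G-1)k}_1$ such that
$$
\tau[\varrho_G(k,k+D)]\le\tau[\cR(k,k+D)]
$$
up to an error that can be made small.
\end{lemma}

\begin{lemma}\label{eval}
The parameters in~\eqref{frozen} can be chosen so that $\mathfrak e/\kappa$ is small and
$$
\tau[\cR(k,U)]\le(\abs{\Omega_1}-c_0B_1)/B
$$
up to a small error.
\end{lemma}

Choose the parameters by Lemma~\ref{eval}, and then $G$ by Lemma~\ref{gauge}. Let $\ell$ be large, let $t_0$ be uniformly distributed in $[0,\ell]$, and put $t_j=t_0+j\ell$. On $[t_j,t_{j+1})$ we use the formulas~\eqref{frozen} and $Z=0$, with $Y$, $\hat N$ and $G$ frozen at time $t_j$. We impose the conditions $Y\psi=0$ at both ends of each interval, so that $a\in H^1$. These conditions and the jumps of $G$ contribute $O(1/\ell)$ to the value.

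We claim that, with these frozen coefficients,
\begin{equation}\label{slow}
\nm{k(t)-k(t_j)}_2=o(1),\qquad\nm{D(t)-D(t_j)}_1=o(1).
\end{equation}
By Lemma~\ref{two}(ii), $\nm{f(\chi(t)-\chi(t_j))h}_2\lesssim n^{-1/2}$. Since $\nm{p^{1/2}}\le n^{1/4}$, this gives the first relation. It also gives the second one for the blocks containing $Y$, whose rank is bounded.

Now consider $D_1$ and $D_2$. By truncation and polynomial approximation of $\Theta'$, they are close in $\nm\cdot_1$ to linear combinations of words $f_0\chi f_1\cdots\chi f_r$ with bounded $f_i$ that vanish for large $\nu$. The increments of such words are $o(1)$ in $\nm\cdot_2$. The increments of $D_1$ and $D_2$ are also close in $\nm\cdot_1$ to finite fields. We multiply by the range projections of these finite fields and apply the Cauchy--Schwarz inequality. This proves~\eqref{slow}.

It remains to check~(a). We have $a'=T_1\psi'$, so
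$$
2\ip{\varpi,a'}-2\ip{T^*\varpi,\psi'}\le\ip{\varpi,(k-TT^*)\varpi}+(1-\kappa/2)\nm{P^\perp\psi'}^2.
$$
By~\eqref{split},
$$
\nm{p\psi}^2\le\ip{a,(k_0+D_1)a}+2\nm{C_1P^\perp\psi}^2.
$$
We apply~\eqref{mult} at time $t$ with $z=Y\psi$. Writing $X_j=X(t_j)$, we obtain
$$
\nm{q\psi}^2\ge\ip{z,\hat Nz}-n^{-1/2}\nm z^2-\Lambda'^2n^{1/2}\nm{(X-X_j)e\psi}^2-\Lambda'\ip{z,(X-X^2-X_j+X_j^2)z}.
$$
We use this inequality with the factor $1-\kappa$. Lastly, with $g=\one_{\Omega_0}$,
$$
\nm{\abs{\nabla\vartheta}\psi}^2\le o(1)\bigl(\nm{gP\psi}^2+\nm{g\one(0\le A<1)\psi}^2+\nm{q\psi}^2\bigr).
$$
In the error terms we split $\psi=P\psi+P^\perp\psi$. By Lemma~\ref{codim}, all terms in $P^\perp\psi$ are absorbed by the unused part $\frac\kappa2\cE(\psi)$, at a cost $O(\mathfrak e/\kappa)+o(1)$ with an absolute constant. The other error terms are forms in $a$ that are $o(1)$ in $\nm\cdot_1$, and we add them to $U$. This gives~(a). Conditions (b) and (c) follow from the bounds already obtained and from
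$$
p^{1/2}(U-p)p^{1/2}\le2\nm C^2+o(n)\le n/2+o(n).
$$

By~\eqref{sens}, \eqref{slow} and the two lemmas, $\cV\le(\abs{\Omega_1}-c_0B_1)/B$ up to an error that can be made small. Since $B\le B_1+\abs{\Omega\setminus\Omega_1}$ and $c_0\le1$, this bound is at most $\abs\Omega/B-c_0$. So Prop.~\ref{red} again contradicts~\eqref{contr}.

\section{Proof of Theorem~A: the rate of the frozen system}\label{rates}
\subsection{Proof of Lemma~\ref{gauge}}
We begin with a single pair of operators $k$ and $U=k+D$. Let $u=k^{1/2}Uk^{1/2}$ and $0<\eps\le\frac12$. Put
$$
V=\eps k^2+(u-\eps k^2)_+,
$$
so that $V\ge u$ and $V\ge\eps k^2$. We claim that
\begin{equation}\label{major}
\Tr V^{1/2}\le\cR(k,U)+2\sqrt\eps\,\nm D_{\rm tr}.
\end{equation}
Let $E=\one(u-\eps k^2<0)$ and $S=(Ek^2E)^{1/2}$. The diagonal blocks of $V$ are $E^\perp uE^\perp$ and $\eps S^2$. By concavity and the min-max principle, $\Tr V^{1/2}\le\cR(k,U)+\sqrt\eps\Tr S$. Next, $(1-\eps)S^2\le Ek^{1/2}\abs Dk^{1/2}E$. Let $z_i$ be orthonormal eigenvectors of $S$ with eigenvalues $s_i>0$. Since $EkE\le S$, the vectors $s_i^{-1/2}k^{1/2}z_i$ have Gram matrix at most one. Hence $(1-\eps)\Tr S\le\nm D_{\rm tr}$, which proves~\eqref{major}.

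Since $k\le\eps^{-1/2}V^{1/2}$, concavity now gives, for any symmetric $D'$,
\begin{equation}\label{cont}
\cR(k,U+D')\le\Tr\bigl(V+k^{1/2}\abs{D'}k^{1/2}\bigr)^{1/2}\le\cR(k,U)+2\sqrt\eps\,\nm D_{\rm tr}+\frac{\nm{D'}_{\rm tr}}{2\sqrt\eps}.
\end{equation}

We return to fields and fix a small $\eps$. By the hypotheses there are a number $L$ and a symmetric finite field $D_0$, supported on the subspace $\{k\le L\}$, such that $\nm{D-D_0}_1\le\eps$ for large $n$. Let $\Pi_0$ be its range projection, and put $\tilde k=k+\mu\Pi_0$. The non-zero spectrum of $\tilde k^{1/2}(k+D_0)\tilde k^{1/2}$ is that of
$$
(k^{1/2},\sqrt\mu\,\Pi_0)^*(k+D_0)(k^{1/2},\sqrt\mu\,\Pi_0).
$$
This differs from its value at $\mu=0$ by a field of bounded rank and norm $O(\sqrt\mu)$. By Rotfel'd's inequality,
$$
\tau[\cR(\tilde k,k+D_0)]\le\tau[\cR(k,k+D_0)]+O(\mu^{1/4}).
$$
Since $\nm{\one(\tilde k\le\mu^2)\Pi_0}^2\le\mu$, the compression $\tilde D$ of $D_0$ to $\{\tilde k>\mu^2\}$ satisfies $\nm{\tilde D-D_0}_1=O(\sqrt\mu)$. For small $\mu$, two applications of~\eqref{cont} give
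$$
\tau[\cR(\tilde k,\tilde k+\tilde D)]\le\tau[\cR(k,k+D)]+O(\sqrt\eps),
$$
with a constant that depends only on $\nm D_1$.

Form $V$ for the pair $\tilde k$, $\tilde k+\tilde D$. The subspace $\{k\le L\}\cap\{\tilde k>\mu^2\}$ reduces both operators, and $V=\tilde k^2$ on its complement. Put $G=\tilde k^{-1/2}V^{1/2}\tilde k^{-1/2}$ on this subspace, and $G=1$ on the complement. Then $\sqrt\eps\le G\lesssim1$. The identity
$$
V^{1/2}(V^{1/2}-\tilde k)+(V^{1/2}-\tilde k)\tilde k=V-\tilde k^2
$$
and the bound $\nm{V-\tilde k^2}_1\le2\nm{\tilde k^{1/2}\tilde D\tilde k^{1/2}}_1$ give $\nm{G-1}_1\lesssim1$. Also $\nm{(G-1)k}_1\le L\nm{G-1}_1$.

Finally, $\tilde k+\tilde D\le G\tilde kG$, so that $\varrho_G(\tilde k,\tilde k+\tilde D)=\Tr V^{1/2}$. By monotonicity,
$$
\varrho_G(k,k+D)\le\Tr V^{1/2}+\eps^{-1/2}\nm{D-\tilde D}_{\rm tr}.
$$
Together with~\eqref{major}, this proves the lemma with an error $O(\sqrt\eps)$.\qed

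\subsection{Smooth functions of the cross-section}
\begin{lemma}\label{smooth}
There is an absolute constant $c_0\in(0,1]$ with the following property. Let $F$ be smooth, non-decreasing, zero near $(-\infty,0]$, constant near $+\infty$, and at least $\frac12$ on $[1,\infty)$. Let $v$ be as in Sect.~\ref{caseB}. Then $\cD(F,v)\le-c_0B_1/B$ up to an error that is small for all large $\Lambda$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $f$ be a fixed smooth function that is constant near $\pm\infty$. We show that, locally uniformly in $\mu$,
\begin{equation}\label{cov}
\cD(F,f(\cdot+\mu))=e^{-\mu/2}\cD(F,f)+o(1).
\end{equation}
By~\eqref{LS} and polynomial approximation, we may assume that $F=x^j$ with $j\ge2$ and that $f$ vanishes for $\nu\ge l$. For smooth compactly supported Fourier multipliers $f_i(\eta)$ put
$$
\cT(f_1,\ldots,f_j)=\tau(\chi f_1\chi f_2\cdots\chi f_j)-\tau(\chi f_1\cdots f_j).
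$$
This is $O(1)$ for bounded symbols, since deleting an inner $\chi$ produces two commutators. It does not change when all multipliers are translated by the same vector. We differentiate this invariance for $(\eta_if,f,\ldots,f)$ in the direction $\eta_i$, and sum over $i$. In each term we then move $\eta_i$ to the differentiated factor $h_i=2\eta_if'(A)$. The result is
\begin{equation}\label{sumrule}
d\,\cT(f,\ldots,f)+2j\,\cT((n+A)f',f,\ldots,f)=\sum\pm\sum_i\tau([\eta_i,\chi]X_i).
\end{equation}
The outer sum is finite, and $X_i=(f\chi)^rh_i(\chi f)^{j-1-r}$ with $0\le r\le j-1$.

Let $E=\one(A\le l+1)$. The bound $\mathcal K\lesssim(1+\abs\zeta^2)^{-1}$ in~\eqref{kernel} gives $\sum_i\nm{E[\eta_i,\chi]E}_2^2\lesssim1$. Commuting all factors $\chi$ to the left, we get $X_i=\chi f^{j-1}h_i+X_i'$ with $\sum_i\nm{X_i'}_2^2\lesssim n$. Here we use $\sum_ih_i^2\lesssim n$ and
$$
[h_i,\chi]f=2f'[\eta_i,\chi]f+2[f',\chi]\eta_if.
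$$
As $X_i=EX_iE$, the terms $X_i'$ contribute $O(\sqrt n)$ to~\eqref{sumrule}. The remaining term has the form~\eqref{kernel} with the kernel
$$
\pm\iint\one(\nu+\omega\le l+1)\,2\abs\zeta\gamma\,f^{j-1}f'(\nu)\,d\mu(\nu,\gamma).
$$
Without the indicator this integral vanishes. So the kernel is $O(\abs\zeta^2)$ for $\abs\zeta\le1$, and it is $O(1/\abs\zeta)$ for $\abs\zeta\ge1$. This term is therefore $O(1)$.

Dividing~\eqref{sumrule} by $2n$, we obtain $j\cT(f',f,\ldots,f)=-\frac12\cT(f,\ldots,f)+O(n^{-1/2})$. Applied to $f(\cdot+\mu)$, this is a differential equation in $\mu$ that gives~\eqref{cov}.

\emph{Step 2.} Let $f\le v$ be smooth, non-increasing, equal to $v$ for $\nu\ge-L$, and constant for $\nu\le-L-2$. We show that $\cD(F,v)-\cD(F,f)$ is small for fixed $\Lambda$ and large $L$. Put $v_s=f+s(v-f)$ and $h=(v-f)^{1/2}$. Choose $F_1\in C_0^\infty(0,\infty)$ with $F'\le F_1^2$. For large $L$ the function $F(v_s)$ does not depend on $s$, and $hF_1(v_s)=0$. By Duhamel's formula,
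$$
\nm{h(e^{ir\chi v_s\chi}-e^{irv_s})\chi}_2\le\abs r\,\nm{h[v_s,\chi]}_2.
$$
Fourier inversion now gives
$$
0\le\frac d{ds}\cD(F,v_s)\le\nm{hF_1(\chi v_s\chi)}_2^2\lesssim\nm{h[v_s,\chi]}_2^2,
$$
and the last norm is small by truncation.

\emph{Step 3.} For $0\le\mu\le\Lambda$ we have $f(A+\mu)\le p^2-\mu$, and $F$ takes the same values on these two symbols. Hence
$$
\cD(F,f(\cdot+\mu))\le\cD(F(\cdot-\mu),p^2).
$$
Let $\rho\ge0$ be smooth on $[0,\Lambda]$, equal to $\mu$ on $[0,\Lambda/2]$ and to zero near $\Lambda$, with $\rho\le\mu$ and $\int\abs{\rho''}$ bounded independently of $\Lambda$. Put $\Phi(x)=\int F(x-\mu)\rho(\mu)\,d\mu$. By~\eqref{cov},
$$
\Bigl(\int\rho e^{-\mu/2}d\mu\Bigr)\cD(F,f)\le\cD(\Phi,p^2)+o(1),
$$
where the integral lies between $1$ and $4$. We have
$$
\Phi''(x)=F(x)+\int F(x-\mu)\rho''(\mu)\,d\mu\ge\tfrac12\one(x\ge1)-2c_F\one(x\ge\Lambda/2),
$$
with $c_F$ depending only on $F$. By Berezin's inequality,
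$$
\cD(\Phi,p^2)\le\tfrac14\cD((x-1)_+^2,p^2)-c_F\cD((x-\Lambda/2)_+^2,p^2).
$$

Put $f_r=(p^2-r)_+$. Since $p^2-1\le f_1$, we have $\cD((x-1)_+^2,p^2)\le-\frac12\nm{[\chi,f_1]}_2^2$. In~\eqref{kernel} for this commutator we restrict to $\nu\in[-3,-2]$ and $\gamma\in[1,2]$, and find $\mathcal K\gtrsim\min(\abs\zeta^2,1)$. Thus $\nm{[\chi,f_1]}_2^2\gtrsim B_1/B$ with an absolute constant.

For the other term we use the inequality $\Tr V_+^2\ge2\Tr VS-\Tr S^2$, valid for $S\ge0$, with $S=\chi f_r\chi$. It gives
$$
\cD((x-r)_+^2,p^2)\ge-2\nm{[\chi,p^2]}_2\nm{[\chi,f_r]}_2.
$$
The right-hand side is small for large $r=\Lambda/2$. This proves the lemma.
\end{proof}

\subsection{The edge of the band}
Let $\phi$ be smooth, concave and non-decreasing on $[0,\infty)$, equal to $x$ on $[0,1]$ and constant on $[2,\infty)$. Put $\phi_\delta(x)=\delta\phi(x/\delta)$.

\begin{lemma}\label{edge}
If $\fm_+=0$, then $\cD(\phi_\delta,p)$ is small for all small $\delta$.
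\end{lemma}
\begin{proof}
Let $f_\delta(x)=x/(x+\delta)$. A fixed multiple of $\delta f_\delta$ minus $\phi_\delta$ is concave. By Berezin's inequality it therefore suffices to estimate $\cD(\delta f_\delta,p)=\tau(V)$, where on the range of $\chi$
$$
V=\delta^2\bigl(\chi(p+\delta)^{-1}\chi-(\chi p\chi+\delta)^{-1}\bigr).
$$
We have $V\le\delta$ and
$$
\ip{z,Vz}=\delta^2\min_{\psi=\chi\psi}\bigl\lVert(p+\delta)^{1/2}\bigl((p+\delta)^{-1}z-\psi\bigr)\bigr\rVert^2.
$$
The choice $\psi=\chi(p+\delta)^{-1}z$ gives $0\le V\le S^*(p+\delta)S$ with $S=[f_\delta(p),\chi]\chi$. Hence
$$
\tau(V)\le\tau\bigl(\min(S^*pS,\delta)\bigr)+\delta\nm S_2^2.
$$
The function $\delta^{1/4}f_\delta(p)$ is a symbol of order $\frac18$, uniformly in $\delta$. So the last term is $O(\sqrt\delta)$.

For $\delta<\delta_0$ put $h=f_\delta(p)-f_{\delta_0}(p)$. Then
$$
p^{1/2}[h,\chi]=[p^{1/2}h,\chi]-[p^{1/2},\chi]h.
$$
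Here $\delta_0^{-1/4}p^{1/2}h$ is a symbol of order $\frac18$, and $\delta_0^{-1/4}h$ is a weight of order $\frac18$, both uniformly. So $\nm{p^{1/2}[h,\chi]}_2=O(\delta_0^{1/4})$. By Lemma~\ref{compact}, all fields $p^{1/2}S$ with $\delta<\delta_0$ are then close to one finite field $S_0$. It remains to note that
$$
\tau\bigl(\min(S^*pS,\delta)\bigr)\le\delta\,\tau[\operatorname{rank}S_0]+\nm{p^{1/2}S-S_0}_2^2.\qedhere
$$
\end{proof}

\subsection{Proof of Lemma~\ref{eval}}
The parameters are chosen in the order $\delta$, $\Lambda$, $\kappa$, $\sigma$, and then $\Pi$ and $\sigma'$. In particular, $\mathfrak e$ is small compared with $\kappa$ and $\delta$. On the range of $\chi$ put
$$
W=T_1^*UT_1,\qquad W_0=\chi p^2\chi,\qquad N_*=\chi Y^*\hat NY\chi.
$$
Then $\cR(k,U)=\Tr(M^{1/2}WM^{1/2})_+^{1/2}$, and
\begin{equation}\label{W}
\ip{\psi,W\psi}=\nm{\chi p\psi}^2+\nm{\Theta^{1/2}C\psi}^2+2\nm{C_1P\psi}^2-(1-\kappa)\ip{\psi,N_*\psi}.
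\end{equation}
We split $\sqrt{x_+}=F_0(x)+F_1(x)$, where $F_0(x)=\phi_\delta(\sqrt{x_+})$. Both functions are non-decreasing. The function $F_0$ is concave on $[0,\infty)$, and $F_1$ is smooth and vanishes for $x\le\delta^2$.

\emph{Step 1: the choice of $\Pi$ and $\sigma'$.} The number $\ip{\psi,N_*\psi}$ is the maximum, over $z$ in the range of $\Pi$, of the right-hand side of~\eqref{mult} minus $\sigma'\nm z^2$. Hence $0\le N_*\le N$, and
\begin{equation}\label{exact}
\ip{\chi ez,(N-N_*)\chi ez}\le\sigma'\nm z^2\qquad\text{for }z=\Pi z.
\end{equation}
We claim that for any fixed $i_0$ the norms
\begin{equation}\label{strong}
\nm{(N-N_*)^{1/2}N^i\Xi}_2,\qquad i\le i_0,\quad\Xi\in\{W_0,\ \chi P^\perp C^*\},
\end{equation}
can be made small. Since $N\le\Lambda'\chi P^\perp\chi$, both fields $N^{1/2}\Xi$ are $2$-compact. They change little if we replace $p$ by $\min(p,L)$ and multiply on the right by a suitable finite projection. After that, $\Xi=\chi e\Xi'$ with $\Xi'$ finite. Since $N\chi e=\Lambda'\chi e(1-X)$, it suffices to let $\Pi$ project onto the span of the ranges of the fields $X^i\Xi'$, $i\le i_0$, and to use~\eqref{exact} with small $\sigma'$.

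\emph{Step 2: the function $F_0$.} Put
$$
D_3=2p^{-1/2}C^*Cp^{-1/2},\qquad C_2=\Theta^{1/2}CP^\perp\chi,\qquad V=2C_2^*C_2-\tfrac12N_*.
$$
By~\eqref{W}, $W\le\chi p^{1/2}(k_0+D_3)p^{1/2}\chi+V$. Also $p^{1/2}Mp^{1/2}\le k_0+D_2$ and $M\le2$. The eigenvalues of a product of two non-negative operators are monotone in each factor. So Rotfel'd's inequality, used twice, gives
$$
\tau\bigl(F_0(M^{1/2}WM^{1/2})\bigr)\le\tau(\phi_\delta(k_0))+\tau(\phi_\delta(D_2+D_3))+\tau(F_0(2V_+)).
$$
The first term is $\tau(\chi\phi_\delta(p))+\cD(\phi_\delta,p)$. The second is small for small $\delta$, because $D_2+D_3$ is $1$-compact and does not depend on the parameters.

The third term is at most $\sqrt2\int_0^{2\delta}\mathfrak n(s)\,ds$, where $\mathfrak n(s)=\tau(\one(V>s^2))$. We have $\mathfrak n(s)\le\tau[\operatorname{rank}\Theta]$, so a sufficiently short interval $(0,s_0)$ contributes little. For $s\ge s_0$ we use the bound
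$$
\mathfrak n(s)\le2\tau\bigl(C_2(s^2+N_*/2)^{-1}C_2^*\bigr).
$$
By the resolvent identity, the expansion of $(s^2+N/2)^{-1}$ in powers of $\Lambda'-N$, and~\eqref{strong}, we may replace $N_*$ by $N$ with a small error. The variational formula for the inverse then bounds the right-hand side by
$$
2\nm{CP^\perp(s^2+v_-/2)^{-1/2}}_2^2\lesssim s^{-1/2}\nm{CP^\perp\min(q,1)^{-3/4}}_2^2\lesssim s^{-1/2},
$$
with absolute constants. Thus the third term is $O(\sqrt\delta)$. By Lemma~\ref{edge}, up to a small error,
\begin{equation}\label{F0}
\tau\bigl(F_0(M^{1/2}WM^{1/2})\bigr)\le\tau(\chi\phi_\delta(p)).
\end{equation}

\emph{Step 3: the function $F_1$.} Constants may now depend on $\delta$ and $\Lambda$. Put $N'=(1-\kappa)N_*$. By~\eqref{W}, and since $F_1$ is Lipschitz, we may replace $W$ by $W_0-N'$ in an upper bound, with an error $O(\mathfrak e)$.

Next we deform $M$ to $1$ through $M_s=1+s\chi P^\perp\chi$, $0\le s\le\kappa$. Let $(W_0-N')\psi=\mu M_s^{-1}\psi$, with $\mu\ge\delta^2$ and $\ip{\psi,M_s^{-1}\psi}=1$. The derivative of $\mu$ in $s$ is $\mu\nm{P^\perp M_s^{-1}\psi}^2$. For $z=\mu^{-1}M_sW_0\psi$ we have
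$$
\psi-z=-(\mu M_s^{-1}+N')^{-1}N'z,\qquad\nm{N'z}\lesssim\nm{P^\perp z}\lesssim\mu^{-1}\nm{P^\perp W_0\psi}.
$$
Hence $\nm{P^\perp M_s^{-1}\psi}\lesssim\mu^{-1}\nm{P^\perp W_0\psi}$. Summing over the eigenvectors, we see that the derivative of the trace of $F_1$ is $O(\nm{P^\perp\chi p^2}_2^2)=O(1)$. So this deformation costs $O(\kappa)$.

Finally we deform $N'$ to $N$. Put $S=N-N'$, and let $(W_0-N+sS)\psi=\mu\psi$ with $\mu\ge\delta^2$ and $0\le s\le1$. For $z=(\mu+N)^{-1}W_0\psi$ we have $\psi-z=s(\mu+N-sS)^{-1}Sz$. So $\nm{S^{1/2}\psi}\lesssim\nm{S^{1/2}z}$. Expanding the resolvent and summing over the eigenvectors, we bound the derivative of the trace of $F_1$ by a multiple of
$$
\Bigl(\sum_{i\ge0}(\delta^2+\Lambda')^{-i-1}\nm{S^{1/2}(\Lambda'-N)^iW_0}_2\Bigr)^2.
$$
The $i$th norm is at most $\Lambda'^i\nm{N^{1/2}W_0}_2$, and $S\le\kappa N+(N-N_*)$. By~\eqref{strong} the expression is $O(\kappa)$ plus a small error. Since $W_0-N=\chi v\chi$, we conclude that, up to a small error,
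\begin{equation}\label{F1}
\tau\bigl(F_1(M^{1/2}WM^{1/2})\bigr)\le\tau(\chi F_1(p^2))+\cD(F_1,v).
\end{equation}

Write $F_1=F+F_2$, where $F$ is as in Lemma~\ref{smooth}, and $F_2$ is non-decreasing, vanishes below $1$, and has small $\nm{F_2''}_\infty$. This splitting is chosen before $\Lambda$. Since $v\le p^2$, we have $\cD(F_2,v)\le\cD(F_2,p^2)$, which is small by~\eqref{LS}. Now we add~\eqref{F0} and~\eqref{F1}, use $\phi_\delta(p)+F_1(p^2)=p$, and apply Lemma~\ref{smooth}.\qed

\section{Proof of Theorem~A: the divergence constraint}\label{div}
It remains to prove Prop.~\ref{red}. We apply the comparison system to the $d$ transversal components of $u$. We then trade their longitudinal part for the component along the $t$-axis. The exchange has to be exact in the interior, while at the boundary we can afford any error that is $o(n)$.

\subsection{Polarisations}
Let $R=\nabla_y(-\Delta_y)^{-1/2}$. It is an isometry from $L^2$ to $L^2\otimes\R^d$. On $\cH\otimes\R^d$ we let $RR^*$ act on the first summand only, and put $\hat\Pi=1-RR^*$. Scalar fields act componentwise, and their norms are always taken as scalar fields. For a scalar field $X$ with range in the first summand,
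\begin{equation}\label{pol}
\nm{R^*X}_2=\nm X_2,\qquad\nm{R^*X}_1\le\sqrt d\,\nm X_1.
\end{equation}
The first relation holds because the symbol of $R$ is a unit vector. The second follows by writing $X$ as a product of two Hilbert--Schmidt fields.

The sine of the angle between $\eta$ and $\eta+\zeta$ is at most $\min(\abs\zeta/\abs\eta,1)$. So~\eqref{kernel} gives $\nm{[RR^*,\chi]p^{1/2}}_2\lesssim1$. In particular,
$$
\Gamma=PR^*\chi p^{1/2}\hat\Pi\qquad\text{satisfies}\qquad\nm\Gamma_2\lesssim1.
$$

Put $\hat k=\hat\Pi k\hat\Pi$ and $\hat U=\hat\Pi U\hat\Pi$. Then $\tau(\hat k)=d\,\tau(k)-\tau(k_0)+O(1)$. By~\eqref{pol}, the field $\hat U-\hat k$ differs from $(U-k)\otimes1$ by $O(\sqrt n)$ in $\nm\cdot_1$. Further,
$$
(G-1)RR^*k=(G-1)kRR^*+(G-1)[RR^*,k-k_0]+(G-1)p^{1/2}[RR^*,\chi]p^{1/2}.
$$
By (c) and~\eqref{pol}, these three terms are $O(\sqrt n)$, $O(\sqrt n)$ and $O(n^{3/4})$ in $\nm\cdot_1$. So~\eqref{sens} gives
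\begin{equation}\label{trans}
\tau[\varrho_G(\hat k,\hat U)]=d\,\tau[\varrho_G(k,U)]-\abs{\Omega_1}/B+o(n).
\end{equation}

For the last polarisation we introduce the multipliers
$$
s=p/\sqrt n,\qquad m=(1-s^2)^{-1/2}.
$$
Thus $m=\sqrt n/\abs\eta$ on the range of $P$, and $m=1$ elsewhere. Put
\begin{equation}\label{Z0}
Z_0=m^{-1}P\one_\Omega mp^{1/2}=p^{1/2}\one_\Omega+m^{-1}P[\one_\Omega,mp^{1/2}].
\end{equation}
The first term on the right has operator norm at most $n^{1/4}$, and the second is bounded in $\nm\cdot_2$. Also, by Lemma~\ref{two},
$$
\nm{Z_0}_2^2\le\tau(\one_\Omega p)-\tau(\one_\Omega m^{-2}\one_Km^2p)=\abs\Omega/B+O(1).
$$
For $b_0,\varpi_0\in PL^2$ and $b,\varpi\in\cH\otimes\R^d$ we define
$$
h_0=\nm{Z_0b_0-s\Gamma\varpi}^2+\nm{Z_0\varpi_0+s\Gamma b}^2=\nm{Z_0(b_0+i\varpi_0)+is\Gamma(b+i\varpi)}^2.
$$
This form is $J$-invariant, so its rate is $\nm{Z_0}_{\rm HS}^2+\nm{s\Gamma}_{\rm HS}^2$. We extend $G$ by the identity on the variable $b_0$. By~\eqref{Z0}, the substitution defined by $G$ changes $h_0$ by $O(n^{3/4})$ in $\nm\cdot_1$. Hence
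\begin{equation}\label{long}
\tau[\varrho_G(h_0)]\le\abs\Omega/B+o(n).
\end{equation}

\subsection{Proof of Prop.~\ref{red}}
Let $u=(u_0,u_\perp)$ be a smooth divergence-free field with compact support in $\Omega$. Put $\psi=(\cos\vartheta)u_\perp$, and let $a$ be the corresponding path in $\cH\otimes\R^d$.

\emph{Step 1: a reserve.} If $Z=0$, put $\bar\psi=(\sin\vartheta)u_\perp$. The IMS localisation formula gives
$$
Q(u_\perp)=Q(\psi)+Q(\bar\psi)-\int\abs{\nabla\vartheta}^2(\abs\psi^2+\abs{\bar\psi}^2).
$$
The function $\bar\psi$ is supported in $\Omega_0$. We claim that $Q(\bar\psi)\ge\int\frac12\abs{\bar\psi'}^2+2\abs{\bar\psi}^2$ on a subspace of cost $o(n)$. Let $f$ be the Fourier multiplier $(n+3-\abs\eta^2-\xi_1^2/2)_+^{1/2}$ on $\R^n$. For each component, the codimension needed is at most the number of eigenvalues of $f\one_{\Omega_0}f$ greater than one. This is at most $\nm{f\one_{\Omega_0}f}_{\rm HS}^2$. After rescaling $t$, the computation in Lemma~\ref{two}(ii), with $\R^n$ in place of $\R^d$, bounds this by a multiple of $w\int\abs{\hat\one_{\Omega_0}}^2(1+\abs\xi^2)^{-1}$. The claim follows from~\eqref{dilute}.

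If $Z$ has the form~\eqref{Z}, put $\bar\psi=H\psi$ instead, and recall that $\kappa_0=\frac34$. In both cases, after using~(a), the term
$$
\mathcal S=\tfrac14\int\bigl(\nm{\bar\psi'}^2+\nm{\bar\psi}^2\bigr)dt
$$
remains at our disposal.

\emph{Step 2: the new variables.} Put
$$
\varphi=mPu_0,\qquad b_0=p^{1/2}\varphi,\qquad b=\hat\Pi a.
$$
The equation $\operatorname{div}u=0$ gives $PR^*u_\perp=\varphi'/\sqrt n$. Therefore
$$
PR^*\psi=\varphi'/\sqrt n+z_2,\qquad a=b+Rp^{1/2}z,\qquad z=\varphi'/\sqrt n+z_1,
$$
where $z_2=-PR^*(1-\cos\vartheta)u_\perp$ and $z_1=z_2+R^*Z\psi$. Since $1-\cos\vartheta\le\sin\vartheta$, the vector $z_1$ is obtained from $\bar\psi$ by a bounded field. By~\eqref{pol}, the field $\bar\psi\mapsto pz_1$ is bounded in $\nm\cdot_2$.

We call a term \emph{negligible} if it is bounded above by a sum of terms of the following three kinds:
\begin{itemize}
\item a quadratic form in $(b_0,b,\varpi_0,\varpi)$ that is $o(n)$ in $\nm\cdot_1$;
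\item $\nm{X\bar\psi}^2$ with $\nm X_2^2=o(n)$;
\item $\nm{XP^\perp u_0}^2$ with $\nm{XP^\perp q^{-1/2}}_2^2=o(n)$.
\end{itemize}
By Lemma~\ref{codim}, terms of the last two kinds are absorbed by $\mathcal S+\frac12\cE(u_0)$ at a cost $o(n)$.

We apply (a) to the components of $\psi$, with momentum $\hat\Pi\varpi$. For $x=T^*\hat\Pi\varpi$ we have
$$
2\ip{x,\psi'}\le\nm{x-Rsp\varphi}^2+\nm{P\psi'}^2+2\ip{sp\varphi,R^*\psi'}.
$$
After integration by parts, the last term becomes $-2\ip{s\varphi',s\varphi'+pz_2}$. By (c) and~\eqref{pol}, $R^*x$ differs from $\Gamma\varpi$ by a field that is $O(\sqrt n)$ in $\nm\cdot_1$. The pairing of this difference with $sp\varphi=sp^{1/2}b_0$ is negligible.

For the remaining component we use $u_0'=\one_\Omega u_0'$. This gives
$$
2\ip{\varpi_0,b_0'}\le2\ip{Z_0\varpi_0,\varphi'}+2\nm{P^\perp\one_\Omega mp^{1/2}\varpi_0}^2+\tfrac12\nm{P^\perp u_0'}^2,
$$
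and the middle term is negligible. We also have $Pu_0=m^{-1}\varphi$ and $m^{-2}+s^2=1$. Adding these relations, we obtain, up to negligible terms,
\begin{multline}\label{sum}
\int\bigl(2\ip{\varpi_0,b_0'}+2\ip{\varpi,b'}\bigr)dt\le Q(u)-\mathcal S-\tfrac12\cE(u_0)\\
+\int\bigl(\ip{\varpi,\hat k\varpi}+\ip{b,\hat Ub}+I_1+I_2\bigr)dt,
\end{multline}
where
\begin{align*}
I_1&=\nm{p\varphi}^2-2\ip{s\Gamma\varpi,p\varphi},\\
I_2&=2\ip{Z_0\varpi_0,\varphi'}-\nm{m^{-1}\varphi'}^2-2\ip{s\varphi',s\varphi'+pz_2}+\ip{a,Ua}-\ip{b,Ub}.
\end{align*}
We show that $I_1+I_2\le h_0$ up to negligible terms.

\emph{Step 3: the term $I_1$.} We have $p\varphi=Z_0b_0+r$ with $r=m^{-1}P\one_Kpm^2u_0$. Hence
$$
I_1\le\nm{p\varphi-s\Gamma\varpi}^2\le\nm{Z_0b_0-s\Gamma\varpi}^2+2\ip{p\varphi,r}-2\ip{s\Gamma\varpi,r}.
$$
Here $\ip{p\varphi,r}=\ip{\one_Kpu_0,\one_Kpm^2u_0}$. Both entries are commutators applied to $u_0=m^{-1}p^{-1/2}b_0+P^\perp u_0$. By Lemma~\ref{two}(i), their squared norms are negligible. So is $\nm{\Gamma\varpi}^2$. Thus $I_1\le\nm{Z_0b_0-s\Gamma\varpi}^2$ up to negligible terms.

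\emph{Step 4: the term $I_2$.} Put $\Gamma_1=p^{1/2}R^*(U-k_0)$. Let $V$ be the square root of the positive part of $R^*p^{1/2}(U-p)p^{1/2}R$. By (b), \eqref{pol} and the inequality $k_0\le p$,
$$
\nm{\Gamma_1}_1+\nm{\Gamma_1}_2\lesssim\sqrt n,\qquad\nm V_2\lesssim1,\qquad\nm V^2\le4n/5.
$$
We have
$$
\ip{a,Ua}-\ip{b,Ub}\le\nm{pz}^2+\nm{Vz}^2+2\ip{\Gamma b,pz}+2\ip{\Gamma_1b,z}.
$$
We substitute $pz=s\varphi'+pz_1$ and put $y_0=Z_0\varpi_0+s\Gamma b+n^{-1/2}\Gamma_1b$. This gives
\begin{multline*}
I_2\le2\ip{y_0,\varphi'}-\nm{\varphi'}^2+\nm{Vz}^2+2\ip{sp\varphi',R^*Z\psi}\\
+\nm{pz_1}^2+2\ip{\Gamma b,pz_1}+2\ip{\Gamma_1b,z_1}.
\end{multline*}
The terms on the second line are negligible. For the last one this follows from (b) and the bound
$$
2\abs{\ip{X_ib,X_ip^{1/2}Rz_1}}\le n^{-1/2}\nm{X_ib}^2+n^{1/2}\nm{X_ip^{1/2}Rz_1}^2.
$$
Next, $\nm{Vz}^2\le\frac{17}{16n}\nm{V\varphi'}^2+17\nm{Vz_1}^2$, and the last term is negligible. If $Z$ has the form~\eqref{Z}, then
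$$
2\ip{sp\varphi',R^*Z\psi}\le\tfrac18\nm{\bar\psi}^2+8\alpha^2\nm{gE_0Rsp\varphi'}^2.
$$
The first term uses at most half of $\mathcal S$. The field in the second term has norms $\nm\cdot$ and $\nm\cdot_2$ of order $n^{-1/2}$. So in both cases the additional terms in $\varphi'$ have the form $\nm{V_1\varphi'}^2$, with $\nm{V_1}^2\le\frac9{10}$ and $\nm{V_1}_2^2\lesssim1/n$. Maximising over $\varphi'$, we get
$$
2\ip{y_0,\varphi'}-\nm{\varphi'}^2+\nm{V_1\varphi'}^2\le\nm{y_0}^2+10\nm{V_1y_0}^2.
$$
By~\eqref{Z0}, $\nm{V_1Z_0}_2\lesssim1$ and $n^{-1/2}\nm{Z_0^*\Gamma_1}_1\lesssim n^{1/4}$. Hence the right-hand side equals $\nm{Z_0\varpi_0+s\Gamma b}^2$ up to negligible terms.

\emph{Step 5: conclusion.} We return to~\eqref{sum}. On a subspace of cost $d\mathfrak c+o(n)$, the hypothesis of Lemma~\ref{osc} holds for the path $(b_0,b)$ and the form
$$
h=\ip{\varpi,\hat k\varpi}+\ip{b,\hat Ub}+h_0+h_1,
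$$
where $h_1\ge0$ and $\nm{h_1}_1=o(n)$. The number $\cN$ does not depend on the rotation, so we may take the expectation of the resulting bound. By~\eqref{trans} and~\eqref{long},
$$
\frac{\cN}{wB}\le d\,\cV+\frac{\abs\Omega-\abs{\Omega_1}}B+o(n).
$$
The middle term is bounded. This proves Prop.~\ref{red}, and completes the proof of Theorem~A.\qed

\section{Final remarks}

\noindent
{\it 1.} For a bounded smooth domain, the integral in Theorem~A is asymptotic to $(n/\pi\lambda)^{1/2}\abs{\partial\Omega}$ as $\lambda\to\infty$. The remainder is then of surface order $\lambda^{(n-1)/2}$.

\medskip
\noindent
{\it 2.} The large dimension is used in three essential ways. It makes the cross-sections vary slowly in a random direction, by Lemma~\ref{two}(ii). It gives the shift relation~\eqref{cov}. It also makes the boundary error of one polarisation negligible in Sect.~\ref{div}. None of these steps is available in a fixed small dimension.

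\medskip
\noindent
{\it 3.} It would be interesting to find an explicit value of $n_0$. With the present method this requires a quantitative form of the alternative in Sect.~\ref{alt}.

\end{document}
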